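\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lip}{Lip}
\def\R{\mathbb{R}}
\def\eps{\varepsilon}
\def\wt{\widetilde}
\def\H{\mathcal{H}}
\def\K{\mathcal{K}}
\def\T{\mathcal{T}}
\def\W{\mathcal{W}}
\def\pv{\operatorname{p.v.}}

\title[Measures with finite Riesz transform]{On the structure of a measure whose Riesz transform is finite almost everywhere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study an arbitrary finite measure in $\R^d$ on the set where its $s$-dimensional Riesz transform is finite, for $s\in(0,d]$.

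Tolsa proved that a planar measure whose maximal Cauchy transform is finite almost everywhere consists of atoms, a rectifiable part, and a part of zero linear density. In higher dimensions, theorems of this type have been available only under additional assumptions on the density.

We remove these assumptions. Where the principal value exists, the measure is a sum of rectifiable measures of dimensions $k\leq s$ and a measure of zero $s$-density. Where the maximal transform is finite and the upper density is infinite, it is a sum of rectifiable measures of dimensions $k<s$. This extends Tolsa's theorem to codimension one in every $\R^d$. We also extend to $\R^d$ a theorem of Jones and Poltoratski on conjugate Poisson integrals of singular measures. The proof adapts the comparison of truncated integrals through transportation distances due to Jaye and Merch\'an.
\end{abstract}
\maketitle

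\section{Introduction}

In this paper we determine the restrictions that the finiteness of a Riesz transform places on a measure at its points of infinite density. Throughout, $s\in(0,d]$, $\sigma$ is a non-zero finite complex Borel measure in $\R^d$, and $\mu=|\sigma|$. Put
$$R_r\sigma(x)=\int_{|x-y|>r}\frac{x-y}{|x-y|^{s+1}}\,d\sigma(y),\qquad R_*\sigma(x)=\sup_{r>0}|R_r\sigma(x)|,$$
and
$$\overline D(x)=\limsup_{r\to0}\frac{\mu(B(x,r))}{r^s}.$$
The \emph{principal value} exists at $x$ if $R_r\sigma(x)$ has a finite limit as $r\to0$.

\begin{definition}
Let $k\in\{0,\dots,d\}$. A measure is \emph{$k$-rectifiable} if it is absolutely continuous with respect to the Hausdorff measure $\H^k$ and is carried by countably many $k$-dimensional Lipschitz graphs. For $k=0$ this means purely atomic, and for $k=d$ absolutely continuous.
\end{definition}

Mattila \cite{M} in the plane, and Mattila and Preiss \cite{MP} in $\R^d$, first deduced rectifiability from the existence of principal values. They assumed that the lower density is positive. For the Cauchy transform, all density assumptions were eventually removed by Tolsa \cite{To1}.

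\begin{thm}[Tolsa]\label{planar}
Let $d=2$, $s=1$ and $\sigma=\mu$. If $R_*\mu<\infty$ $\mu$-almost everywhere, then $\mu$ is the sum of a purely atomic measure, a $1$-rectifiable measure, and a measure of zero linear density.
\end{thm}

The proof rests on Menger curvature, which has no positive counterpart for $s>1$. What is known in higher dimensions concerns the set where $0<\overline D<\infty$. If the principal value exists on a part of this set of positive measure, then $s$ is an integer (Ruiz de Villa and Tolsa \cite{RVT}) and that part is $s$-rectifiable (Tolsa \cite{To2}). For $s=d-1$, finiteness of $R_*\mu$ is enough, by the work of Nazarov, Tolsa and Volberg \cite{NToV}. The description of principal values by Jaye and Merch\'an \cite{JM1,JM2} also assumes that the upper density is finite.

This assumption is used in an essential way. In the integer case, the proofs begin by extracting a piece of $\mu$ on which the Riesz transform is bounded in $L^2$, by the $T(b)$ theorem of Nazarov, Treil and Volberg. Apart from atoms, no such piece exists where $\overline D=\infty$. To our knowledge, the problem of extending Theorem \ref{planar} to higher dimensions has remained open for this reason.

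\subsection{The structure theorems}
Atoms are not the only source of infinite density. If $k<s$ and $\mu$ is $\H^k$ restricted to a $k$-dimensional disc, then $\overline D=\infty$ and the principal value exists at $\mu$-almost every point, by symmetry. Our first theorem says that every example lives on sets of integer dimension in this way.

\begin{thm}\label{maxthm}
The restriction of $\mu$ to the set $\{R_*\sigma<\infty,\ \overline D=\infty\}$ is a sum $\sum_{0\leq k<s}\mu_k$, where $k$ is an integer and $\mu_k$ is $k$-rectifiable.
\end{thm}

In particular, if $\mu$ vanishes on Lipschitz graphs of dimension less than $s$, then $\overline D<\infty$ almost everywhere on $\{R_*\sigma<\infty\}$. For such measures the density assumption in the results above is automatically satisfied. In general we have the following.

\begin{thm}\label{pvthm}
The restriction of $\mu$ to the set where the principal value exists and $\overline D>0$ is a sum $\sum_{0\leq k\leq s}\mu_k$, where $k$ is an integer and $\mu_k$ is $k$-rectifiable.
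\end{thm}

In codimension one we obtain the exact analogue of Theorem \ref{planar}.

\begin{cor}\label{codimone}
Let $d\geq2$, $s=d-1$ and $\sigma=\mu$. If $R_*\mu<\infty$ $\mu$-almost everywhere, then $\mu=\mu_0+\dots+\mu_{d-1}+\mu'$, where $\mu_k$ is $k$-rectifiable and $\overline D=0$ $\mu'$-almost everywhere.
\end{cor}

\begin{remark}
We do not settle whether $R_*\mu<\infty$ implies rectifiability on the set $\{0<\overline D<\infty\}$ when $s\in\{2,\dots,d-2\}$. This is the qualitative David--Semmes problem. A solution for Ahlfors regular measures was recently announced in \cite{OAI}. Theorem \ref{maxthm} shows that this problem is all that separates Corollary \ref{codimone} from the other integer codimensions.
\end{remark}

\subsection{On the growth of conjugate Poisson integrals}
Jones and Poltoratski \cite{JP} proved that the conjugate Poisson integral of a continuous singular measure on the line cannot grow more slowly than its Poisson integral, except on a null set for that measure. They also discussed the corresponding questions for Riesz transforms in $\R^d$. A related planar result is in \cite{To1}. Our second goal is to find all points at which slow growth occurs, for all $d$ and $s$. Set
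$$\wt R_r\sigma(x)=\int\frac{(x-y)\,d\sigma(y)}{(|x-y|^2+r^2)^{(s+1)/2}},\qquad M(x,r)=\sup_{t\geq r}\frac{\mu(B(x,t))}{t^s}.$$

\begin{definition}
The measure $\mu$ is \emph{$k$-flat at} $x\in\supp\mu$ if every sequence $r_i\to0$ has a subsequence along which $\mu(x+r_i\,\cdot)/\mu(B(x,r_i))$ converges weakly to a positive multiple of $\H^k|_L$, for some $k$-dimensional linear subspace $L$.
\end{definition}

\begin{thm}\label{growththm}
For $\mu$-almost every $x$ with $\overline D(x)=\infty$, the following are equivalent:
\begin{enumerate}
\item $R_r\sigma(x)=o(M(x,r))$ as $r\to0$;
\item $\wt R_r\sigma(x)=o(M(x,r))$ as $r\to0$;
\item $\mu$ is $k$-flat at $x$ for some integer $k<s$.
\end{enumerate}
\end{thm}

For $s=d$, the function $\wt R_r\sigma$ is, up to a constant, the system of conjugate harmonic functions of the Poisson integral $P_r\sigma$.

\begin{cor}\label{poisson}
Let $s=d$ and let $\sigma$ be singular. At $\mu$-almost every $x$, one has $\wt R_r\sigma(x)=o(|P_r\sigma(x)|)$ if and only if $\mu$ is $k$-flat at $x$ for some $k\leq d-1$. If $\mu$ vanishes on sets of Hausdorff dimension at most $d-1$, this happens almost nowhere.
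\end{cor}

There are only countably many $0$-flat points (Lemma \ref{atoms}), so for $d=1$ we recover the theorem of Jones and Poltoratski. For $k\geq1$, condition (3) cannot be improved to rectifiability. Indeed, Carleson \cite{Car} constructed singular measures on the line that are $1$-flat at every point.

All these results come from Theorem \ref{GenThm}, which is stated in Section \ref{gensec}.

\section{Preliminaries and Notation}

\begin{itemize}
\item Balls $B(x,r)$ are open, and $B^n(z,r)$ denotes a ball in $\R^n$. Weak convergence is tested on continuous functions of compact support. We write $A\lesssim B$ if $A\leq CB$. From Section \ref{basic} on, $C$ depends only on $d$ and $s$ unless stated otherwise.

\item We write $\sigma=h\mu$ with $|h|=1$. Density points and Lebesgue points are taken with respect to $\mu$, or to the measure under discussion.

\item For a measure $\nu$, put $D^n_\nu(x,r)=r^{-n}\nu(B(x,r))$ and $M_\nu(x,r)=\sup_{t\geq r}D^s_\nu(x,t)$. Thus $M=M_\mu$, and we abbreviate $D=D^s_\mu$. Note that
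\begin{equation}\label{Mcont}
\begin{gathered}
M(x',r)\leq\Bigl(1+\frac{|x-x'|}{r}\Bigr)^sM(x,r),\\
M(x,br)\leq\max(1,b^{-s})M(x,r).
\end{gathered}
\end{equation}

\item We set $\nu_{x,r}=\nu(x+r\,\cdot)$ and $\nu^{x,r}=\nu_{x,r}/(r^sM_\nu(x,r))$. The measures $\nu^{x,r}$ belong to
$$\K=\{\nu\geq 0:\ \nu(B(0,t))\leq t^s\text{ for all }t\geq1\},$$
which is compact and metrizable in the weak topology. We let $\T(x)$ be the set of limit points of $\mu^{x,r}$ as $r\to0$. It is closed, and may contain the zero measure.

\item A \emph{flat measure} of dimension $n$ is $c\H^n|_L$, with $c\geq0$ and $L$ an affine $n$-plane. The transportation distance and the transportation number are
$$F_{x,r}(\nu,\lambda)=\frac1{r^{n+1}}\sup\Bigl|\int f\,d(\nu-\lambda)\Bigr|,\qquad \alpha^n_\nu(x,r)=\inf_\lambda F_{x,r}(\nu,\lambda).$$
The supremum is over $1$-Lipschitz $f$ vanishing outside $B(x,r)$. The infimum is over flat measures of dimension $n$ whose plane contains $x$. As in \cite{JM2}, $\alpha^n_\nu$ is small if $\nu$ is nearly flat, and also if it has small density.

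\item Fix a smooth non-decreasing $\eta$ with $\eta=0$ on $[0,1]$ and $\eta=1$ on $[2,\infty)$. Put
$$T^n_r\sigma(x)=\int\eta\Bigl(\frac{|x-y|}{r}\Bigr)\frac{x-y}{|x-y|^{n+1}}\,d\sigma(y),$$
and $T^n_{r,t}=T^n_r-T^n_t$, $T^n_*\sigma=\sup_r|T^n_r\sigma|$.

\item We use two standard facts from \cite{Mbook}. A measure is absolutely continuous with respect to $\H^s$ on the set where its upper $s$-density is finite. If $\mu|_E$ is $s$-rectifiable, then $\overline D<\infty$ $\mu$-almost everywhere on $E$.
\end{itemize}

\section{The general theorem}\label{gensec}

\subsection{Balanced points}
The hypotheses of the theorems in the introduction have a common weakening.

\begin{definition}
A point $x$ is \emph{balanced} if $\overline D(x)>0$ and
$$\lim_{u\to0}\ \sup_{0<r<t\leq u}\frac{|\wt R_r\sigma(x)-\wt R_t\sigma(x)|}{M(x,r)}=0.$$
\end{definition}

\begin{thm}\label{GenThm}
Up to a $\mu$-null set, the set of balanced points is a disjoint union of Borel sets $E_k$, indexed by the integers $0\leq k\leq s$, with the following properties.
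\begin{enumerate}
\item If $k<s$, then $\mu$ is $k$-flat at every point of $E_k$.
\item If $k<s$, then $\mu$ restricted to $E_k\cap\{R_*\sigma<\infty\}$ is $k$-rectifiable.
\item If $s$ is an integer, then $\mu|_{E_s}$ is $s$-rectifiable.
\end{enumerate}
\end{thm}

\subsection{Scheme of proof}
In Sections \ref{intro} and \ref{blowups} we show that, at a typical balanced point, the measures in $\T(x)$ are symmetric in the sense of Mattila, and then that they are flat. This part builds on the methods of Preiss \cite{P} and Mattila and Preiss \cite{MP}. Normalizing by the running maximum $M(x,r)$ takes the place of a lower density bound.

Flatness does not prevent the density from drifting to infinity, as Carleson's measures show. To stop this drift we use the main idea of Jaye and Merch\'an \cite{JM2}, who developed a method of Mattila and Verdera \cite{MV}. When transportation numbers are small, a truncated integral at a single point can be exchanged for a regularized integral nearby, with an error that is small and not merely bounded. The comparison is made in three ranges of scales. The unit scale cancels by reflection symmetry, the intermediate scales by closeness to a symmetric measure, and the long range is handled by the smoothness of the kernel.

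In \cite{JM2} this turns an $L^2$ bound into pointwise convergence. We use it in the opposite direction. Pointwise information about $\sigma$, for which no $L^2$ theory is available, becomes an $L^2$ estimate for a smooth measure on a graph (Section \ref{three}). On the graph, the tangential part of the Riesz transform controls the density and the normal part controls the slope. Hence neither can move.

The graph comes from a stopping time construction in the manner of David and Semmes \cite{DS} and L\'eger \cite{L}. The control of the slope by the normal part is due to Tolsa \cite{To2}, and transportation numbers were used to run such a construction in \cite{JM3}. In those arguments an upper bound on the density is a hypothesis. Here it is part of the conclusion.

\section{Main applications}

We first deduce the results of the introduction from Theorem \ref{GenThm}. By Fubini's theorem,
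\begin{equation}\label{average}
\wt R_r\sigma(x)=\int_0^\infty R_{vr}\sigma(x)\,w'(v)\,dv,\qquad w(v)=\Bigl(\frac{v^2}{1+v^2}\Bigr)^{(s+1)/2}.
\end{equation}
Here $w'\geq0$, $\int_0^\infty w'=1$, and $w'(v)\lesssim v^s$.

\subsection{Theorems \ref{maxthm} and \ref{pvthm}}
If $R_*\sigma(x)<\infty$ and $\overline D(x)=\infty$, then $\wt R_r\sigma(x)$ is bounded and $M(x,r)\to\infty$. So $x$ is balanced. By part (3) of Theorem \ref{GenThm}, $\overline D<\infty$ almost everywhere on $E_s$. Part (2) now gives Theorem \ref{maxthm}.

If the principal value exists at $x$, then $R_*\sigma(x)<\infty$, and $\wt R_r\sigma(x)$ converges by (\ref{average}). So $x$ is balanced whenever $\overline D(x)>0$. Parts (2) and (3) give Theorem \ref{pvthm}.

\subsection{Corollary \ref{codimone}}
The set $\{\overline D=\infty\}$ is covered by Theorem \ref{maxthm}. The remaining part is known. Every subset of $\{0<\overline D<\infty\}$ of positive measure contains a set $G$ of positive measure on which $\mu$ is comparable to $\H^{d-1}$. Since $R_*\mu<\infty$, the theorem of Nazarov, Treil and Volberg (see \cite[Theorem 8.13]{Tbook}) lets us shrink $G$ so that the Riesz transform is bounded in $L^2(\mu|_G)$. By \cite{NToV}, a set of finite $\H^{d-1}$ measure with bounded Riesz transform is rectifiable. An exhaustion completes the proof.

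\subsection{Theorem \ref{growththm} and Corollary \ref{poisson}}
If (1) holds, then $|R_t\sigma(x)|\leq C(x)M(x,t)$ for all $t>0$. So (2) follows from (\ref{average}), (\ref{Mcont}) and dominated convergence. If (2) holds, then $x$ is balanced. Since $\overline D<\infty$ almost everywhere on $E_s$, we get (3) for almost every such $x$.

Assume (3), and let $x$ be a Lebesgue point of $h$. Flatness gives
\begin{equation}\label{dimk}
\frac{\mu(B(x,2r))}{\mu(B(x,r))}\to2^k,\quad\text{and hence}\quad\frac{\log\mu(B(x,r))}{\log r}\to k.
\end{equation}
Fix $\beta\in(k,s)$. Then $\mu(B(x,t))\leq C(x)(t/r)^\beta\mu(B(x,r))$ for $r\leq1$ and $t\geq r$. Therefore the region $|y-x|>\Lambda r$ contributes $O(\Lambda^{\beta-s})$ to $R_r\sigma(x)/D(x,r)$. The rest tends to zero, because the blow-ups of $\sigma$ are multiples of flat measures through the origin, which are even and do not charge spheres centred there. This proves (1).

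Now let $s=d$ and let $\sigma$ be singular, so that $\overline D=\infty$ $\mu$-almost everywhere. We always have $|P_r\sigma(x)|\lesssim M(x,r)$. At a $k$-flat Lebesgue point of $h$ with $k<d$, the argument just given shows that $|P_r\sigma(x)|$, $D(x,r)$ and $M(x,r)$ are comparable for small $r$. This proves the first statement of Corollary \ref{poisson}. By (\ref{dimk}), the set of $k$-flat points has Hausdorff dimension at most $k$, which proves the second.

\section{Introductory lemmas}\label{intro}

\subsection{Symmetric measures}
A measure $\nu$ of polynomial growth is \emph{symmetric about} $z$ if
$$\int(y-z)e^{-a|y-z|^2}\,d\nu(y)=0\quad\text{for all }a>0.$$
By uniqueness for the Laplace transform, this implies $\int(y-z)f(|y-z|)\,d\nu(y)=0$ whenever the integral converges absolutely. We call $\nu$ \emph{symmetric} if it is symmetric about every point of its support. Let $\operatorname{rk}\nu$ be the dimension of the affine span of $\supp\nu$.

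Part (1) below is a form of a moment computation in \cite{MP}. The use of analyticity in part (2) is as in \cite{KP}.

\begin{lemma}\label{symm}
Let $\nu\neq0$ be symmetric, with $\nu(B(0,t))\leq Ct^\beta$ for $t\geq1$. Let $W$ be the affine span of $\supp\nu$, and let $m=\dim W$.
\begin{enumerate}
\item We have $m\leq\beta$.
\item Either $\nu=c\H^m|_W$, or $\nu$ is carried by countably many smooth $(m-1)$-dimensional submanifolds of $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $0\in\supp\nu$. Put $d\nu_a=e^{-a|y|^2}d\nu$ and $\Phi(a)=\nu_a(\R^d)$. For $z\in\supp\nu$,
$$\int(y-z)e^{2a\langle z,y\rangle}\,d\nu_a(y)=0=\int y\,d\nu_a(y).$$
Expand the exponential, using $2a|\langle z,y\rangle|\leq\frac a4|y|^2+4a|z|^2$. For $a\leq1$ we get
\begin{align*}
\Bigl|2a\int y\langle z,y\rangle\,d\nu_a-z\Phi(a)\Bigr|&\leq C_z\int(a^2|y|^3+a|y|)e^{-3a|y|^2/4}\,d\nu\\
&\leq C_z'\sqrt a\,\Phi(a/2).
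\end{align*}
The vector on the left is linear in $z$, and $\supp\nu$ contains a basis of $W$. Taking the trace on $W$ gives $|2a\Phi'(a)+m\Phi(a)|\leq C\sqrt a\,\Phi(a/2)$. So $H(a)=a^{m/2}\Phi(a)$ satisfies $|H'(a)|\leq Ca^{-1/2}H(a/2)$.

If $m>\beta$, then $H(a)\to0$ as $a\to0$. Integration gives $\sup_{(0,a]}H\leq C\sqrt a\sup_{(0,a]}H$. This is impossible for small $a$, since $H>0$. Part (1) follows.

The functions $u_a(z)=\int e^{-a|z-y|^2}d\nu(y)$ are real analytic on $W$, and their gradients vanish on $\supp\nu$. If all of them are constant, we let $a\to\infty$ and find $\nu=c\H^m|_W$. Otherwise $\supp\nu$ lies in the zero set of an analytic function $f\not\equiv0$ on $W$. This zero set is covered by the countably many manifolds $\{\partial^\gamma f=0,\ \nabla\partial^\gamma f\neq0\}$.
\end{proof}

\subsection{Moving the centre}
The next lemma is Preiss's shift principle \cite{P}, with our normalization.

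\begin{lemma}\label{shift}
For $\mu$-almost every $x$ the following holds. If $\nu\in\T(x)$, $z\in\supp\nu$ and $0<b\leq1$, then a positive multiple of $\nu^{z,b}$ belongs to $\T(x)$. If $M_\nu(z,b)\geq(1+|z|)^s$, then $\nu^{z,b}$ itself belongs to $\T(x)$.
\end{lemma}

\begin{proof}
Let $(U_j)$ be a countable base of $\K$. By (\ref{Mcont}), the sets
$$S_{j,m}=\{x:\ \mu^{x,r}\notin U_j\text{ for all }r<1/m\}$$
are closed. Almost every $x$ is a density point of each of these sets that contains it. Fix such an $x$, and let $\nu_i=\mu^{x,r_i}\to\nu$ with $r_i\to0$.

We have $\mu^{x+r_iz,\,br_i}=\nu_i^{z,b}$. Treating the radii below and above $1$ separately, we see that every limit point of $M_{\nu_i}(z,b)$ lies between $M_\nu(z,b)>0$ and $\max\{M_\nu(z,b),(1+|z|)^s\}$. Pass to a subsequence along which $\nu_i^{z,b}\to\nu'$. It suffices to show that $\nu'\in\T(x)$.

If not, choose $U_j\ni\nu'$ whose closure is disjoint from $\T(x)$. Then $x\in S_{j,m}$ for some $m$. Since $z\in\supp\nu$ and $x$ is a density point, there are $x_i\in S_{j,m}$ with $|x_i-x-r_iz|=o(r_i)$. By (\ref{Mcont}), $\mu^{x_i,br_i}\to\nu'\in U_j$. This contradicts $x_i\in S_{j,m}$.
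\end{proof}

\begin{lemma}\label{atoms}
The measure $\mu$ is $0$-flat at no more than countably many points.
\end{lemma}

\begin{proof}
Each such point belongs, for some $m$, to the set of $x\in\supp\mu$ with $\mu(B(x,4r))\leq\frac32\mu(B(x,r))$ for all $r<1/m$. Suppose that two points of this set are at distance $2r<2/m$. Then each of the two balls of radius $r$ about them has at most half the measure of the other, which is impossible. So the set is discrete.
\end{proof}

\section{Blow-ups at a balanced point}\label{blowups}

In this section $x$ is a balanced point, a Lebesgue point of $h$, and satisfies the conclusion of Lemma \ref{shift}. Constants may depend on $x$.

\begin{lemma}\label{symlimit}
Every $\nu\in\T(x)$ is symmetric, and is also symmetric about $0$. Moreover,
\begin{equation}\label{twotrunc}
T^s_r\sigma(x)-\wt R_r\sigma(x)=o(M(x,r))\quad\text{as }r\to0.
\end{equation}
\end{lemma}

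\begin{proof}
Let $\mu^{x,r_i}\to\nu$ with $r_i\to0$. If $f$ is continuous and $f(y)=O(|y|^{-s-2})$, then the growth bound in $\K$ and the Lebesgue point property give
\begin{equation}\label{testlimit}
\frac1{r_i^sM(x,r_i)}\int f\,d\sigma_{x,r_i}\to h(x)\int f\,d\nu.
\end{equation}
Apply this to the difference of the kernels of $\wt R_t$ and $\wt R_1$. The left side tends to zero, by (\ref{Mcont}) and because $x$ is balanced. Differentiating the resulting identity in $t^2$, we obtain
$$\int y\,(|y|^2+t^2)^{-(s+3)/2}\,d\nu(y)=0\quad\text{for all }t>0.$$
Up to a constant, the left side is the Laplace transform at $t^2$ of the function $a\mapsto a^{(s+1)/2}\int ye^{-a|y|^2}d\nu$. Hence $\nu$ is symmetric about $0$. By Lemma \ref{shift}, it is symmetric about every point of its support.

Finally, the difference of the kernels of $T^s_1$ and $\wt R_1$ is continuous, is $O(|y|^{-s-2})$, and has the form $yf(|y|)$. So (\ref{twotrunc}) follows from (\ref{testlimit}) and the compactness of $\K$.
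\end{proof}

Since $\overline D(x)>0$, there are $r_i\to0$ with $D(x,r_i)\gtrsim M(x,r_i)$. This is clear if $M(x,\cdot)$ is bounded. Otherwise, take radii at which the supremum defining $M(x,r)$ is nearly attained. Thus $\T(x)\neq\{0\}$, and we can define
$$k(x)=\min\{\operatorname{rk}\nu:\ \nu\in\T(x),\ \nu\neq0\}.$$
By Lemma \ref{symm}, every non-zero $\nu\in\T(x)$ satisfies $k(x)\leq\operatorname{rk}\nu\leq s$.

\begin{lemma}\label{minimal}
If $\nu\in\T(x)$ is non-zero and $\operatorname{rk}\nu=k(x)$, then $\nu$ is flat of dimension $k(x)$, and its plane contains $0$.
\end{lemma}

\begin{proof}
Suppose that $\nu$ is not flat. By Lemma \ref{symm}, it charges a smooth manifold $\Sigma$ of dimension $k(x)-1<s$. Since $\H^s(\Sigma)=0$, we can pick a $\nu$-density point $z$ of $\Sigma$ at which the upper $s$-density of $\nu$ is infinite. Choose $b_j\to0$ with
$$D^s_\nu(z,b_j)\geq\tfrac12M_\nu(z,b_j)\to\infty.$$
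By Lemma \ref{shift}, $\nu^{z,b_j}\in\T(x)$ for large $j$. Any limit point of this sequence belongs to $\T(x)$, is non-zero, and is supported in the tangent space of $\Sigma$ at $z$. This contradicts the definition of $k(x)$.

So $\nu$ is flat. It is symmetric about $0$, so its plane contains $0$.
\end{proof}

In particular, if $k(x)=s$, then $\T(x)$ consists of $s$-dimensional flat measures through $0$, possibly zero. Together with (\ref{twotrunc}), this gives
\begin{equation}\label{critical}
\lim_{u\to0}\ \sup_{0<r\leq t\leq u}\frac{\alpha^s_\mu(x,r)+|T^s_{r,t}\sigma(x)|}{M(x,r)}=0\qquad\text{if }k(x)=s.
\end{equation}
If $k(x)<s$, the density grows as we zoom in, and flatness persists.

\begin{lemma}\label{persist}
If $k=k(x)<s$, then $\mu$ is $k$-flat at $x$.
\end{lemma}

\begin{proof}
Fix $\beta$ with $k<\beta<\min(s,k+1)$, and put $f(r)=\mu(B(x,r))$. By Lemmas \ref{symm} and \ref{minimal}, a non-zero $\nu\in\T(x)$ with $\nu(B(0,t))\lesssim t^\beta$ for $t\geq1$ is a $k$-dimensional flat measure through $0$. We claim that
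\begin{equation}\label{doubling}
f(2r)<2^\beta f(r)\quad\text{for all small }r.
\end{equation}

Choose $r_i\to0$ such that $\mu^{x,r_i}$ converges to a non-zero flat measure of dimension $k$. Then $M(x,r_i)\lesssim D(x,r_i)$. Also $f(2br_i)/f(br_i)\to2^k$, locally uniformly in $b\in(0,\infty)$.

If the claim is false, choose $u_i\leq r_i$ such that the inequality in (\ref{doubling}) fails at $u_i$ and holds on $[2u_i,r_i]$. Then $u_i/r_i\to0$, and
$$f(t)\lesssim(t/u_i)^\beta f(2u_i)\quad\text{for }2u_i\leq t\leq r_i.$$
Since $\beta<s$ and $M(x,r_i)\lesssim D(x,r_i)$, it follows that $M(x,2u_i)\lesssim D(x,2u_i)$. Thus every limit point of $\mu^{x,2u_i}$ is non-zero and has growth of order $\beta$. It is therefore flat of dimension $k$, and $f(2u_i)/f(u_i)\to2^k$. This contradicts the choice of $u_i$.

Given (\ref{doubling}), the same estimates with $r_i$ replaced by a fixed radius show that every element of $\T(x)$ is non-zero and has growth of order $\beta$. So all of them are flat of dimension $k$.
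\end{proof}

\section{Measures with small transportation number}\label{basic}

Fix an integer $n\in[1,d]$. Write $\R^d=\R^n\times\R^{d-n}$ and $x=(\pi x,x^\perp)$, and let $\lambda_0$ be Lebesgue measure on $\R^n\times\{0\}$. The following proposition is the core of the paper. It assumes no growth condition and no $L^2$ bound.

\begin{prop}\label{mainprop}
Let $\sigma_i=h_i\mu_i$ be finite complex measures with $\mu_i=|\sigma_i|$. Let $G_i\subset B(0,10)$ be Borel sets, and let $\delta_i\to0$. Suppose that
\begin{equation}\label{hypA}
\mu_i\to\lambda_0\text{ weakly},\quad\mu_i(B(0,10)\setminus G_i)\to0,\quad\int_{B(0,10)}|h_i-1|\,d\mu_i\to0,
\end{equation}
and that, for $x\in G_i$ and $0<r\leq1$,
\begin{equation}\label{hypB}
\alpha^n_{\mu_i}(x,r)+|T^n_{r,1}\sigma_i(x)|\leq\delta_i\Bigl(1+\sup_{r\leq t\leq1}D^n_{\mu_i}(x,t)\Bigr).
\end{equation}
Then there are Borel sets $H_i$ such that $\mu_i|_{H_i}$ is $n$-rectifiable and $\mu_i(B(0,1)\setminus H_i)\to0$.
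\end{prop}

The proof ends in Section \ref{endprop}. Until then, $i$ is large and usually omitted, and we write $T=T^n$. The symbol $o(1)$ denotes a quantity that tends to zero as $i\to\infty$, uniformly in all points, scales and cubes. The \emph{blow-up} of a measure $\nu$ at $(x,r)$ is $r^{-n}\nu_{x,r}$.

\subsection{The stopping time}
Let $\eps=\eps(d)>0$ be the constant of Lemma \ref{linear} in the appendix. A flat measure is \emph{admissible} if it is the image of $c\,dz$ under $z\mapsto(z,a(z))$, where $a:\R^n\to\R^{d-n}$ is affine, $\|\nabla a\|\leq\eps$ and $|c-1|\leq\eps$.

By (\ref{hypA}), we may shrink $G$ so that $\sup_G|x^\perp|=o(1)$. Then we can choose $\vartheta=\vartheta_i\to0$ so slowly that $\delta_i=o(\vartheta_i)$ and
$$F_{x,r}(\mu,\H^n|_{x+\R^n})\leq\vartheta\quad\text{for }x\in G,\ \vartheta\leq r\leq1.$$
Call $x\in G$ \emph{regular at scale} $r$ if $F_{x,r}(\mu,\lambda)\leq\vartheta$ for some admissible $\lambda$ whose plane contains $x$. This is a closed condition on $(x,r)$. Define the Borel function
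$$t_0(x)=\inf\{t>0:\ x\text{ is regular at every scale in }[t,1]\}\in[0,\vartheta].$$
Regularity and (\ref{hypA}) give
\begin{equation}\label{growth}
\mu(B(x,r))\lesssim r^n\quad\text{for }x\in G,\ t_0(x)\leq r\leq100.
\end{equation}

\begin{lemma}\label{flatlimit}
Let $x_i\in G_i$ and $r_i\in(0,1]$, with $r_i\geq t_0(x_i)$. Along a subsequence, the blow-ups of $\mu_i$ at $(x_i,r_i)$ converge to an admissible measure $\lambda$ whose plane contains $0$. If $r_i=t_0(x_i)$ for all $i$, then $\lambda\neq\lambda_0$.
\end{lemma}

\begin{proof}
If $r_i$ is bounded below along a subsequence, the limit along it is $\lambda_0$. If $r_i\to0$, then for each $\Lambda\geq1$ the point $x_i$ is eventually regular at scale $\Lambda r_i$. The first statement follows.

If $r_i=t_0(x_i)$, then $x_i$ fails to be regular at some scale $t_i\in[r_i/2,r_i]$. By (\ref{hypB}) and (\ref{growth}), $\alpha^n_{\mu_i}(x_i,t_i)\lesssim\delta_i=o(\vartheta_i)$. So there is a flat measure $\lambda_i$ through $x_i$ with $F_{x_i,t_i}(\mu_i,\lambda_i)\leq\vartheta_i$, and it is not admissible. If $\lambda=\lambda_0$, then the blow-ups of $\lambda_i$ would converge to $\lambda_0$, and $\lambda_i$ would be admissible for large $i$.
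\end{proof}

\begin{lemma}\label{cone}
For all $x,x'\in G$, we have $|x-x'|\lesssim|\pi x-\pi x'|+t_0(x')$.
\end{lemma}

\begin{proof}
Otherwise, along a subsequence there are $x,x'\in G$ such that $r=|x-x'|>0$ and $|\pi x-\pi x'|+t_0(x')=o(r)$. Since $\sup_G|x^\perp|=o(1)$, we have $r\to0$. We may assume that the blow-ups at $(x',r)$ converge to an admissible $\lambda$ through $0$, and that $(x-x')/r\to e$. Here $|e|=1$ and $\pi e=0$, so $e\notin\supp\lambda$.

By (\ref{growth}) at $x'$, we have $\sup_{2r\leq t\leq1}D^n_\mu(x,t)\lesssim1$. Thus $\alpha^n_\mu(x,2r)\to0$ by (\ref{hypB}). So in $B(e,2)$ the measure $\lambda$ agrees with a flat measure whose plane contains $e$. This flat measure is non-zero, because $0\in B(e,2)\cap\supp\lambda$. Hence $e\in\supp\lambda$, a contradiction.
\end{proof}

Let $H=\{x\in G:t_0(x)=0\}$. By Lemma \ref{cone}, $H$ lies on a Lipschitz graph. By (\ref{growth}), $\mu|_H$ is $n$-rectifiable. Choose $\tau=\tau_i\in(0,1)$ with $\mu(\{x\in G:0<t_0(x)\leq\tau\})=o(1)$. It remains to prove that
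\begin{equation}\label{goal}
\mu(S)=o(1),\qquad\text{where }S=\{x\in G\cap B(0,1):\ t_0(x)>\tau\}.
\end{equation}

\subsection{The graph}
For $x\in G$ and $z\in\R^n$, put
$$t_1(x)=\max\{t_0(x),\tau,|x|-1\},\qquad\ell(z)=\inf_{x\in G}\bigl(t_1(x)+|z-\pi x|\bigr).$$
Then $\ell$ is $1$-Lipschitz, and $\max(\tau,|z|-1)\leq\ell(z)\leq|z|+2$.

Let $\W$ be the family of maximal dyadic cubes $Q\subset\R^n$ with $20\diam Q\leq\inf_Q\ell$. These cubes partition $\R^n$. Write $\ell_Q=\diam Q$, and let $z_Q$ be the centre of $Q$. We have
\begin{equation}\label{whitney}
19\ell_Q\leq\ell(z)\leq43\ell_Q\quad\text{for }z\in3Q.
\end{equation}
So there is a smooth partition of unity $\varphi_Q\geq0$, with $\supp\varphi_Q\subset2Q$ and $|\nabla^j\varphi_Q|\lesssim\ell_Q^{-j}$ for $j\leq2$.

Let $\W_0$ consist of the cubes for which $2Q$ meets $B^n(0,8)$. They satisfy $\ell_Q<1$ and $\sum_{\W_0}\ell_Q^n\lesssim1$. For $Q\in\W_0$, pick $x_Q\in G$ with
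$$t_1(x_Q)+|\pi x_Q-z_Q|\leq44\ell_Q.$$
We attach to each $Q\in\W$ an admissible measure $\lambda_Q$, with parameters $c_Q$ and $a_Q$.
\begin{itemize}
\item If $2Q\not\subset B^n(0,2)$, then $\ell_Q\geq1/43$, and we take $\lambda_Q=\lambda_0$.
\item Otherwise, $\lambda_Q$ is given by the regularity of $x_Q$ at the scale $\min\{1,\max(t_1(x_Q),\ell_Q)\}$, which is comparable to $\ell_Q$.
\end{itemize}
Lemma \ref{flatlimit} and (\ref{hypA}) show the following.
\begin{itemize}
\item[($\star$)] For any choice of cubes $Q=Q_i\in\W_0$, there is a subsequence along which the blow-ups of $\mu$ and of $\lambda_Q$ at $(x_Q,\ell_Q)$ converge to the same admissible measure through $0$.
\end{itemize}

Suppose that $Q,Q'\in\W_0$ and $2Q\cap2Q'\neq\varnothing$. Then $\ell_Q$ and $\ell_{Q'}$ are comparable, and $|x_Q-x_{Q'}|\lesssim\ell_Q$ by Lemma \ref{cone}. So ($\star$) gives
$$|c_Q-c_{Q'}|+\|\nabla a_Q-\nabla a_{Q'}\|+\ell_Q^{-1}\sup_{3Q}|a_Q-a_{Q'}|=o(1).$$
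If one of two such neighbours is outside $\W_0$, then both carry $\lambda_0$. Define
$$A=\sum_{Q\in\W}\varphi_Qa_Q,\qquad\rho=\sum_{Q\in\W}\varphi_Qc_Q,\qquad\Gamma(z)=(z,A(z)),$$
and let $\nu$ be the image of $\rho\,dz$ under $\Gamma$. The functions $A$ and $\rho-1$ are smooth and vanish outside $B^n(0,2)$. On each $2Q$,
\begin{equation}\label{smooth}
|\rho-c_Q|+\ell_Q|\nabla\rho|+\frac{|A-a_Q|}{\ell_Q}+|\nabla A-\nabla a_Q|+\ell_Q|\nabla^2A|=o(1).
\end{equation}
In particular, $\|\nabla A\|_\infty\leq2\eps$ and $\|\rho-1\|_\infty\leq2\eps$.

\subsection{Comparing $\mu$ with $\nu$}
By Lemma \ref{cone}, ($\star$) and (\ref{smooth}), there is a constant $C_1$ with the following property for $Q\in\W_0$. The parts of $G$ and of the graphs of $a_Q$ and $A$ that lie over $2Q$ are contained in $\{|y^\perp-x_Q^\perp|\leq C_1\ell_Q\}$. Put
$$\psi_Q(y)=\varphi_Q(\pi y)\Bigl(1-\eta\Bigl(\frac{|y^\perp-x_Q^\perp|}{C_1\ell_Q}\Bigr)\Bigr),\qquad\xi_Q=\psi_Q\mu-(\varphi_Q\circ\pi)\nu.$$
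The signed measure $\xi_Q$ is carried by the convex set
$$Z_Q=\{y:\ \pi y\in2Q,\ |y^\perp-x_Q^\perp|\leq2C_1\ell_Q\}.$$
Since $\psi_Q\lambda_Q=(\varphi_Q\circ\pi)\lambda_Q$, we obtain from ($\star$) and (\ref{smooth}) that
\begin{equation}\label{xi}
\Bigl|\int f\,d\xi_Q\Bigr|\leq o(1)\,\ell_Q^n\Bigl(\sup_{Z_Q}|f|+\ell_Q\Lip(f|_{Z_Q})\Bigr).
\end{equation}

The function $\psi=\sum_{\W_0}\psi_Q$ takes values in $[0,1]$ and equals $1$ on $G\cap B(0,8)$. So the non-negative measure $\mu_b=(1-\psi)\mu|_{B(0,8)}$ has mass $o(1)$, and
\begin{equation}\label{decomp}
\mu-\nu=\mu_b+\sum_{Q\in\W_0}\xi_Q\quad\text{in }B(0,8).
\end{equation}
It follows that $\nu\to\lambda_0$ weakly. Since the functions $A$ are uniformly Lipschitz, also $\|A\|_\infty=o(1)$.

\section{Estimates in three ranges of scales}\label{three}

For $p=\Gamma(z)$, write $T_{0,r}\nu(p)=\lim_{u\to0}T_{u,r}\nu(p)$, and put
$$U(z)=\lim_{v\to\infty}T_{0,v}\nu(\Gamma(z)).$$
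These limits exist because $A$ and $\rho-1$ are smooth and compactly supported. The aim of this section is the following.

\begin{prop}\label{Usmall}
We have $\|U\|_{L^2(\R^n)}=o(1)$.
\end{prop}

Fix a large $\Lambda$, on which the terms $o(1)$ may now depend. For $z\in B^n(0,5)$, let $Q\in\W_0$ be the cube containing $z$. Let $r=r(z)$ be a quarter of its side length, and put $t=\min(\Lambda r,1)$ and $p=\Gamma(z)$. Then $|p-x_Q|\lesssim r$ and $t_0(x_Q)\lesssim r$. We split
\begin{equation}\label{split}
\begin{split}
T_{0,1}\nu(p)={}&T_{0,r}\nu(p)+T_{r,t}\mu(p)+T_{t,1}\sigma(p)\\
&+T_{r,1}(\nu-\mu)(p)+T_{t,1}(\mu-\sigma)(p).
\end{split}
\end{equation}
All kernels here are supported in $B(0,8)$.

\subsection{The unit scale}
\begin{lemma}\label{unit}
We have $T_{0,r}\nu(p)=o(1)$.
\end{lemma}

\begin{proof}
The kernel $k(y)=(1-\eta(|y|/r))\,y/|y|^{n+1}$ is odd, vanishes for $|y|\geq2r$, and satisfies $|\nabla k(y)|\lesssim|y|^{-n-1}$. Let $L$ be the derivative of $\Gamma$ at $z$. For $|w|<2r$ we have $z+w\in2Q$, so (\ref{smooth}) gives
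$$\bigl|k(p-\Gamma(z+w))\rho(z+w)+k(Lw)\rho(z)\bigr|\leq o(1)\,r^{-1}|w|^{1-n}.$$
The term $k(Lw)\rho(z)$ cancels under the reflection $w\mapsto-w$. The error has integral $o(1)$.
\end{proof}

\subsection{The intermediate scales}
\begin{lemma}\label{inter}
We have $T_{r,t}\mu(p)=o(1)$.
\end{lemma}

\begin{proof}
Take any sequence of points $z=z_i$. By ($\star$) and (\ref{smooth}), along a subsequence the blow-ups of $\mu$ at $(p,r)$ converge to a flat measure through $0$. We may also assume that $t/r$ converges in $[1,\Lambda]$. The rescaled kernels then converge uniformly, with uniformly bounded supports, to an odd function. Its integral against the flat measure is zero.
\end{proof}

\subsection{The long range}
\begin{lemma}\label{long}
We have $|T_{t,1}\sigma(p)|\lesssim\Lambda^{-1}+o(1)$.
\end{lemma}

\begin{proof}
We may assume $t=\Lambda r<1$. By (\ref{growth}), $\mu(B(x_Q,u))\lesssim u^n$ for $r\leq u\leq100$. So (\ref{hypB}) gives $|T_{t,1}\sigma(x_Q)|\lesssim\delta$. The gradient of the kernel of $T_{t,1}$ at $y$ is $O((t+|y|)^{-n-1})$. Hence
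$$|T_{t,1}\sigma(p)-T_{t,1}\sigma(x_Q)|\lesssim r\int_{B(x_Q,3)}\frac{d\mu(y)}{(t+|y-x_Q|)^{n+1}}\lesssim\frac rt=\frac1\Lambda.\qedhere$$
\end{proof}

\subsection{Changing the measure}
The Riesz transform is bounded in $L^2(\nu)$, with norm depending only on $d$ \cite{CMM}, and $\nu(B(y,u))\lesssim u^n$ for all balls. By the weak type estimate of Nazarov, Treil and Volberg (\cite{NTV}, see also \cite[Chapter 2]{Tbook}), every finite complex measure $\omega$ in $\R^d$ satisfies
\begin{equation}\label{weak}
\nu(\{T_*\omega>u\})\lesssim\|\omega\|/u\quad\text{for all }u>0.
\end{equation}

\begin{lemma}\label{change}
As functions of $z$, the last two terms in (\ref{split}) tend to zero in Lebesgue measure on $B^n(0,5)$.
\end{lemma}

\begin{proof}
For the last term, apply (\ref{weak}) to $(1-h)\mu|_{B(0,8)}$, which has mass $o(1)$.

For the other term, let $P$ run over $\W_0$. Let $\omega_P$ be the point mass at $\Gamma(z_P)\in Z_P$ with weight $\xi_P(\R^d)$. By (\ref{xi}), the measure $\omega=\mu_b+\sum_P\omega_P$ has total variation $o(1)$. By (\ref{decomp}),
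$$|T_{r,1}(\mu-\nu)(p)|\leq2T_*\omega(p)+\sum_P|T_{r,1}(\xi_P-\omega_P)(p)|.$$
The first term is handled by (\ref{weak}).

If $z\in3P$, then $r$ is comparable to $\ell_P$ by (\ref{whitney}). So in all cases $r+\dist(p,Z_P)\gtrsim\ell_P+|z-z_P|$. Applying (\ref{xi}) to the kernel minus its value at $\Gamma(z_P)$, we get
$$|T_{r,1}(\xi_P-\omega_P)(p)|\leq o(1)\frac{\ell_P^{n+1}}{(\ell_P+|z-z_P|)^{n+1}}.$$
The sum of the right sides has integral at most $o(1)\sum_P\ell_P^n=o(1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Usmall}]
Since $\Lambda$ is arbitrary, (\ref{split}) and Lemmas \ref{unit}--\ref{change} show that $T_{0,1}\nu\circ\Gamma\to0$ in measure on $B^n(0,5)$.

The measures $\nu-\lambda_0$ are supported in $B(0,3)$, have bounded total variation, and tend weakly to zero. Also $|T_{1,v}\lambda_0(\Gamma(z))|\lesssim|A(z)|=o(1)$ for all $v>1$, because the tangential component cancels. Thus $U-T_{0,1}\nu\circ\Gamma\to0$ uniformly on $B^n(0,5)$.

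By Lemma \ref{linear}, $\|U\|_{L^4}\lesssim1$. Hence $U\to0$ in $L^2(B^n(0,5))$. For $|z|\geq5$, the value $U(z)$ is the Riesz transform of $\nu-\lambda_0$ at $(z,0)$. So $|U(z)|\leq o(1)|z|^{-n}$ there, which completes the proof.
\end{proof}

\section{Assembling the pieces: The Proof of Theorem \ref{GenThm}}

\subsection{Proof of Proposition \ref{mainprop}}\label{endprop}
By Proposition \ref{Usmall} and Lemma \ref{linear}, $\|\rho-1\|_{L^2}+\|\nabla A\|_{L^2}=o(1)$. Both functions vanish outside $B^n(0,2)$. Therefore the measure
$$\kappa=\pi_\#\mu_b+(|\rho-1|+|\nabla A|)\,dz$$
on $\R^n$ has mass $o(1)$. We claim that
\begin{equation}\label{cost}
\kappa(B^n(\pi x,t_0(x)))\geq c_0\,t_0(x)^n\quad\text{for }x\in S,
\end{equation}
with $c_0>0$ independent of $x$ and of large $i$.

If not, then along a subsequence there are $x\in S$ such that $\kappa(B^n(\pi x,r))=o(r^n)$, where $r=t_0(x)$. By Lemma \ref{flatlimit}, we may assume that the blow-ups of $\mu$ at $(x,r)$ converge to an admissible measure $\lambda\neq\lambda_0$ through $0$.

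Since $t_1(x)=r$, we have $\ell\leq2r$ on $B^n(\pi x,r)$. So the cubes for which $2Q$ meets this ball satisfy $\ell_Q\lesssim r$ and $\sum\ell_Q^n\lesssim r^n$. By (\ref{xi}) and (\ref{decomp}), the blow-ups of $\nu$ also converge to $\lambda$ in $B(0,1)$.

On the other hand, after rescaling, $\rho\to1$ and $\nabla A\to0$ in $L^1(B^n(0,1))$. The rescaled functions $A$ are uniformly Lipschitz, so their oscillation on this ball tends to zero. Hence $\lambda$ has density one on a plane parallel to $\R^n$. That plane contains $0$, so $\lambda=\lambda_0$. This contradiction proves (\ref{cost}).

By the $5r$-covering lemma, there are $x_j\in S$ such that the balls $B_j=B^n(\pi x_j,t_0(x_j))$ are disjoint and the balls $5B_j$ cover $\pi S$. By Lemma \ref{cone}, the balls $B(x_j,Ct_0(x_j))$ cover $S$. Using (\ref{growth}) and (\ref{cost}),
$$\mu(S)\lesssim\sum_jt_0(x_j)^n\leq c_0^{-1}\kappa(\R^n)=o(1).$$
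This is (\ref{goal}), and Proposition \ref{mainprop} is proved. \qed

\subsection{The decomposition}
We return to the original measure $\sigma$. For $k<s$, let $E_k$ be the set of balanced points at which $\mu$ is $k$-flat. If $s$ is an integer, let $E_s$ be the set of the remaining balanced points at which the limit in (\ref{critical}) is zero. These sets are Borel and disjoint. By Section \ref{blowups}, they contain almost every balanced point. This gives part (1) of Theorem \ref{GenThm}. The case $k=0$ of part (2) is Lemma \ref{atoms}.

For the other cases, let $n\geq1$. Put $E=E_n$ if $n=s$, and $E=E_n\cap\{R_*\sigma<\infty\}$ if $n<s$. By exhaustion, it suffices to show that every Borel set $G\subset E$ with $\mu(G)>0$ has a subset of positive measure on which $\mu$ is $n$-rectifiable. We may shrink $G$ first.

In each of the two cases below, we choose a density point $x$ of $G$ that is a Lebesgue point of $h$. We then find $r_i\to0$ and $c_i>0$ such that, after a rotation, the measures
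$$\sigma_i=\frac{\overline{h(x)}}{c_ir_i^n}\,\sigma_{x,r_i}$$
satisfy $|\sigma_i|\to\lambda_0$. With $G_i=r_i^{-1}(G-x)\cap B(0,10)$, this gives (\ref{hypA}). Once (\ref{hypB}) is checked, Proposition \ref{mainprop} shows that $H_i\cap G_i$ has positive measure for large $i$, as required.

\subsection{The case $n=s$}
By Egorov's theorem, we may assume that the limit in (\ref{critical}) is uniform on $G$. Since $\overline D(x)>0$, the set $\T(x)$ has a non-zero element. It is flat of dimension $s$ and passes through $0$, because $\alpha^s_\mu(x,r)=o(M(x,r))$. So we can choose $r_i$ and $c_i$ as above, with $c_i$ a fixed multiple of $M(x,r_i)$.

For $x'\in B(x,10r_i)$ and $r\leq r_i$, (\ref{Mcont}) gives
$$M(x',r)\leq11^sM(x,r_i)+\sup_{r\leq t\leq r_i}D(x',t).$$
So (\ref{hypB}) follows from (\ref{critical}). This proves part (3).

\subsection{The case $1\leq n<s$}
Flatness gives $\alpha^n_\mu(x',r)=o(D^n_\mu(x',r))$ at each $x'\in G$. We may assume that this holds uniformly on $G$, and that $R_*\sigma\leq C_0$ on $G$. Since $\mu$ is $n$-flat at $x$, we can choose $r_i$ and $c_i$ as above, with $c_i$ comparable to $D^n_\mu(x,r_i)$. The bound for $\alpha^n$ in (\ref{hypB}) is then immediate.

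For the other term, let $r\leq r_i$ and put $g(v)=v^{s-n}(\eta(v/r)-\eta(v/r_i))$. For $x'\in G$,
$$|T^n_{r,r_i}\sigma(x')|=\Bigl|\int_0^\infty g'(v)R_v\sigma(x')\,dv\Bigr|\lesssim C_0\,r_i^{s-n}.$$
By (\ref{dimk}), $c_i\geq r_i^{(s-n)/2}$ for large $i$. So $r_i^{s-n}/c_i\to0$, and (\ref{hypB}) holds. This proves part (2), and completes the proof of Theorem \ref{GenThm}. \qed

\appendix
\section{The Riesz transform on a graph of small slope}

For the normal component, an estimate of the following kind is due to Tolsa \cite{To2}. We need the tangential component too, and include a short proof.

\begin{lemma}\label{linear}
There is $\eps=\eps(d)\in(0,\frac1{10})$ with the following property. Let $A:\R^n\to\R^{d-n}$ and $g:\R^n\to\R$ be smooth and compactly supported, with $\|\nabla A\|_\infty\leq2\eps$. Put $\Gamma(z)=(z,A(z))$ and
$$U(z)=\pv\int_{\R^n}\frac{\Gamma(z)-\Gamma(w)}{|\Gamma(z)-\Gamma(w)|^{n+1}}(1+g(w))\,dw,$$
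with the principal value taken at $z$ and at infinity. Then
$$\|g\|_{L^2}+\|\nabla A\|_{L^2}\lesssim\|U\|_{L^2},\qquad\|U\|_{L^4}\lesssim\|g\|_{L^4}+\|\nabla A\|_{L^4}.$$
\end{lemma}

The integrand, symmetrized about $z$, is absolutely integrable. So for $g=\rho-1$ this is the function $U$ of Section \ref{three}.

\begin{proof}
Put $\Psi_\theta(u)=(\theta,u)(1+|u|^2)^{-(n+1)/2}$. In polar coordinates,
$$U(z)=\frac12\int_{S^{n-1}}\pv\int_\R\Psi_\theta\Bigl(\frac{A(z)-A(z-t\theta)}t\Bigr)(1+g(z-t\theta))\,\frac{dt}t\,d\theta.$$
Expand $\Psi_\theta$ in a power series in $u$. The absolute values of the coefficients of degree $j$ have sum at most $C^{j+1}$. On each line in the direction $\theta$, a monomial of degree $j$ produces a Calder\'on commutator
$$\mathcal C_j[b_1,\dots,b_j]f(x)=\pv\int_\R\prod_{l=1}^j\frac{B_l(x)-B_l(y)}{x-y}\,\frac{f(y)}{x-y}\,dy.$$
Here each $B_l$ is a component of $A$ on the line, and $b_l=B_l'$. By \cite{Cal,CMM}, for $q=2$ and $q=4$,
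$$\|\mathcal C_j[b_1,\dots,b_j]f\|_{L^q}\leq C^{j+1}\|f\|_{L^q}\prod_l\|b_l\|_\infty.$$
We have $\mathcal C_01=0$. For $j\geq1$, integration by parts gives
$$\mathcal C_j[b_1,\dots,b_j]1=\frac1j\sum_{l=1}^j\mathcal C_{j-1}[(b_m)_{m\neq l}]\,b_l.$$
So, for small $\eps$, the terms of degree at least $1$ acting on $g$ and the terms of degree at least $2$ acting on $1$ have total $L^q$ norm at most $C\eps(\|g\|_{L^q}+\|\nabla A\|_{L^q})$. What remains is
$$\Bigl(\pv\int\frac{z-w}{|z-w|^{n+1}}\,g(w)\,dw,\ \ \pv\int\frac{A(z)-A(w)}{|z-w|^{n+1}}\,dw\Bigr).$$
The two components are non-zero constant multiples of the classical vector Riesz transform of $g$ and of $(-\Delta)^{1/2}A$. The $L^q$ norm of this pair is thus comparable to $\|g\|_{L^q}+\|\nabla A\|_{L^q}$. For small $\eps$, the other terms can be absorbed.
\end{proof}

\begin{thebibliography}{NToV}

\bibitem[Cal]{Cal} A.~P. Calder\'on, \emph{Cauchy integrals on Lipschitz curves and related operators}, Proc. Nat. Acad. Sci. U.S.A. \textbf{74} (1977), 1324--1327.

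\bibitem[Car]{Car} L. Carleson, \emph{On mappings, conformal at the boundary}, J. Analyse Math. \textbf{19} (1967), 1--13.

\bibitem[CMM]{CMM} R.~R. Coifman, A. McIntosh and Y. Meyer, \emph{L'int\'egrale de Cauchy d\'efinit un op\'erateur born\'e sur $L^2$ pour les courbes lipschitziennes}, Ann. of Math. \textbf{116} (1982), 361--387.

\bibitem[DS]{DS} G. David and S. Semmes, \emph{Singular integrals and rectifiable sets in $\R^n$: Beyond Lipschitz graphs}, Ast\'erisque \textbf{193} (1991).

\bibitem[JM1]{JM1} B. Jaye and T. Merch\'an, \emph{Small local action of singular integrals on spaces of non-homogeneous type}, Rev. Mat. Iberoam. \textbf{36} (2020).

\bibitem[JM2]{JM2} B. Jaye and T. Merch\'an, \emph{On the problem of existence in principal value of a Calder\'on-Zygmund operator on a space of non-homogeneous type}, Proc. Lond. Math. Soc. \textbf{121} (2020).

\bibitem[JM3]{JM3} B. Jaye and T. Merch\'an, \emph{The Huovinen transform and rectifiability of measures}, Adv. Math. \textbf{400} (2022).

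\bibitem[JP]{JP} P.~W. Jones and A.~G. Poltoratski, \emph{Asymptotic growth of Cauchy transforms}, Ann. Acad. Sci. Fenn. Math. \textbf{29} (2004), 99--120.

\bibitem[KP]{KP} B. Kirchheim and D. Preiss, \emph{Uniformly distributed measures in Euclidean spaces}, Math. Scand. \textbf{90} (2002), 152--160.

\bibitem[L]{L} J.-C. L\'eger, \emph{Menger curvature and rectifiability}, Ann. of Math. \textbf{149} (1999), 831--869.

\bibitem[M1]{M} P. Mattila, \emph{Cauchy singular integrals and rectifiability of measures in the plane}, Adv. Math. \textbf{115} (1995), 1--34.

\bibitem[M2]{Mbook} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge University Press, 1995.

\bibitem[MP]{MP} P. Mattila and D. Preiss, \emph{Rectifiable measures in $\R^n$ and existence of principal values for singular integrals}, J. London Math. Soc. \textbf{52} (1995), 482--496.

\bibitem[MV]{MV} P. Mattila and J. Verdera, \emph{Convergence of singular integrals with general measures}, J. Eur. Math. Soc. \textbf{11} (2009), 257--271.

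\bibitem[NToV]{NToV} F. Nazarov, X. Tolsa and A. Volberg, \emph{The Riesz transform, rectifiability, and removability for Lipschitz harmonic functions}, Publ. Mat. \textbf{58} (2014), 517--532.

\bibitem[NTV]{NTV} F. Nazarov, S. Treil and A. Volberg, \emph{Weak type estimates and Cotlar inequalities for Calder\'on-Zygmund operators on nonhomogeneous spaces}, Internat. Math. Res. Notices (1998), no.~9, 463--487.

\bibitem[O]{OAI} OpenAI, \emph{Riesz transforms and uniform rectifiability in higher codimension}, preprint, September 2026.

\bibitem[P]{P} D. Preiss, \emph{Geometry of measures in $\R^n$: distribution, rectifiability, and densities}, Ann. of Math. \textbf{125} (1987), 537--643.

\bibitem[RVT]{RVT} A. Ruiz de Villa and X. Tolsa, \emph{Non existence of principal values of signed Riesz transforms of non integer dimension}, Indiana Univ. Math. J. \textbf{59} (2010), 115--130.

\bibitem[To1]{To1} X. Tolsa, \emph{Growth estimates for Cauchy integrals of measures and rectifiability}, Geom. Funct. Anal. \textbf{17} (2007), 605--643.

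\bibitem[To2]{To2} X. Tolsa, \emph{Principal values for Riesz transforms and rectifiability}, J. Funct. Anal. \textbf{254} (2008), 1811--1863.

\bibitem[To3]{Tbook} X. Tolsa, \emph{Analytic capacity, the Cauchy transform, and non-homogeneous Calder\'on--Zygmund theory}, Progress in Mathematics \textbf{307}, Birkh\"auser, 2014.

\end{thebibliography}

\end{document}
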